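\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{THEOREM}{Theorem}
\renewcommand{\theTHEOREM}{\Alph{THEOREM}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\frg}{\mathfrak{g}}
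\newcommand{\sfA}{\mathsf{A}}
\newcommand{\sfK}{\mathsf{K}}
\newcommand{\vf}{\mathrm{vf}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Rationally connected differential equations]{Rationally connected differential equations satisfy the local-global principle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We introduce a class of underdetermined ordinary differential equations over the function field of a curve that plays the role of rationally connected varieties. For such an equation on a simply connected variety, formal solutions at all points of the curve, singular points included, can be approximated by a rational solution. On a projective variety, solutions in Puiseux series already force the existence of a rational solution. Special cases are the theorem of Graber, Harris, and Starr, weak approximation for rationally connected varieties, and the existence of a non-degenerate oper structure on an arbitrary meromorphic connection.
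\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Main result}
Throughout, $X$ is a smooth connected projective curve over an algebraically closed field $\kk$ of characteristic zero. We write $\F=\kk(X)$, and $\F_x$ for the completion of $\F$ at $x\in X$.

By a theorem of D.~Arinkin \cite{Ar}, a meromorphic connection on $X$ with reductive structure group always has a possibly degenerate oper structure. This says that a certain non-linear differential system, with more unknowns than equations, can be solved in $\F$. We prove a general theorem of this kind, in which no group is present.

Let $Y$ be a smooth geometrically connected quasi-projective variety of dimension $n>0$ over $\F$, with tangent bundle $T$. The $\kk$-linear derivations of $\cO_Y$ form a vector bundle $T_{Y/\kk}\supset T$ of rank $n+1$. An \emph{equation} on $Y$ is a subbundle $H\subset T_{Y/\kk}$ such that $H+T=T_{Y/\kk}$. Put
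\[D:=H\cap T,\qquad Q:=T/D=T_{Y/\kk}/H,\]
and let $\omega:T_{Y/\kk}\to Q$ be the projection. If $L$ is a finite extension of $\F$ or of $\F_x$, the set of \emph{solutions} in $L$ is
\[\Sol(L):=\{\sigma\in Y(L):\sigma^*\omega=0\}.\]
In suitable coordinates $y=(u,z)$, this is the set of solutions of a system
\begin{equation}\label{eq:system}
z'=A(y)u'+b(y).
\end{equation}

A curve $f:\PP^1\to Y_{\overline\F}$ is \emph{horizontal} if it is tangent to $D$. The linearization of this condition is a first order differential operator
\[\cL_f:f^*T\to f^*Q\otimes\Omega_{\PP^1}.\]

\begin{definition}
A horizontal curve $f$ is \emph{very free} if $f^*T$ is ample and
\[\cL_f:H^0(\PP^1,f^*T(-0-\infty))\to H^0(\PP^1,f^*Q\otimes\Omega_{\PP^1})\]
is surjective. An equation is \emph{rationally connected} if it has a very free horizontal curve and $D$ is \emph{bracket generating}: the iterated Lie brackets of local sections of $D$ span $T$ at every point.
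\end{definition}

The surjectivity means that the horizontal deformations of $f$ with $f(0)$ and $f(\infty)$ fixed are unobstructed. Only the pair $(Y,D)$ over $\overline\F$ enters the definition; the term $b$ in \eqref{eq:system} is arbitrary.

\begin{THEOREM}\label{th:main}
Suppose that the equation is rationally connected and that $Y_{\overline\F}$ is simply connected. Then $\Sol(\F)$ is dense in $\prod_{x\in X}\Sol(\F_x)$.
\end{THEOREM}

Here we use the product of the adic topologies. The set $\Sol(\F_x)$ is automatically non-empty away from the finitely many singular points of the equation. Thus solvability in Laurent series at the singular points implies solvability in $\F$, and the expansions of a rational solution at finitely many points can be prescribed to any finite order. The singularities may be irregular, the local solutions may diverge, and $(Y,D)$ need not be isotrivial.

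\subsection{Projective equations}
If $Y$ is projective and carries a rationally connected equation, then $Y_{\overline\F}$ is rationally connected, hence simply connected \cite[Corollary~4.18]{De}. In this case much less is needed locally.

\begin{THEOREM}\label{th:proj}
A rationally connected equation on a projective variety $Y$ has a solution in $\F$ as soon as one of the following conditions holds:
\begin{enumerate}
\item For every $x\in X$, there is a solution in a finite extension of $\F_x$;
\item Global sections generate $Q$ at the generic point of $Y$;
\item After a finite extension of $\F$, the pair $(Y,D)$ is defined over $\kk$.
\end{enumerate}
\end{THEOREM}

Condition (1) is also necessary. We do not know whether it can fail.

\subsection{Generic oper structures}
Let $G$ be a connected reductive group with a Borel subgroup $B$, and let $D$ be the distribution on $G/B$ spanned by the negative simple root spaces. A $G$-connection $\nabla$ over $\F$ lifts the derivations of $\F$ to $Y=(G/B)_\F$. Together with $D$, the lifts span an equation, whose solutions are the possibly degenerate oper structures on $\nabla$. An oper structure is \emph{non-degenerate} if, in the corresponding gauge, the matrix of $\nabla$ has a non-zero component in each negative simple root space.

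\begin{corollary}\label{co:opers}
Every $G$-connection over $\F$, irreducible or not, has a non-degenerate oper structure. It can be chosen to approximate given possibly degenerate oper structures over finitely many of the fields $\F_x$.
\end{corollary}

The existence was proved in \cite{Ar} for irreducible connections and left open in general. For classical groups and semisimple connections without singularities it is due to D.~Beraldo, D.~Kazhdan, and T.~Schlank \cite{BKS}, whose count of equations in the style of Tsen's theorem does not apply to $G_2$. The role of these structures in the geometric Langlands correspondence is explained in \cite{GLC}. Over $\F_x$, existence is a theorem of E.~Frenkel and X.~Zhu \cite{FZ}, and \cite{Ar} raises the question whether the local theorem implies the global one. Theorem~\ref{th:main} supplies this implication, while Theorem~\ref{th:proj} makes Corollary~\ref{co:opers} independent of both \cite{Ar} and \cite{FZ}.

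\subsection{Pfaffian systems in the Tsen range}
Consider a system on $\PP^n_\F$ of the form
\begin{equation}\label{eq:pfaff}
\sum_{j=0}^n a_{ij}(x_0,\dots,x_n)\,x_j'=b_i(x_0,\dots,x_n)\qquad(i=1,\dots,q),
\end{equation}
where $\omega_i=\sum_j a_{ij}dx_j$ is a section of $\Omega_{\PP^n}(d_i)$ and $b_i$ is a form of degree $d_i$. Let $Y\subset\PP^n_\F$ be the open set where the $\omega_i$ are independent and their common kernel $D$ is bracket generating.

\begin{corollary}\label{co:tsen}
Suppose that all $d_i\ge4$ and that $\sum d_i\le n$. If $(\omega_1,\dots,\omega_q)$ lies in a certain dense Zariski open set, then $\PP^n-Y$ has codimension at least two, and Theorem~\ref{th:main} applies to the system \eqref{eq:pfaff} on $Y$ for all $b_1,\dots,b_q$.
\end{corollary}

The bound is that of Tsen's theorem, and it is sharp for rational connectedness: if $\sum d_i>n$, then $\chi(f^*D(-2))<0$ for every $f$, so no horizontal curve is very free.

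\subsection{Relation to rational points}
If $D=T$, solutions are simply points of $Y$. Theorem~\ref{th:proj} then becomes the theorem of T.~Graber, J.~Harris, and J.~Starr \cite{GHS}, and Theorem~\ref{th:main} gives weak approximation for rationally connected varieties. The latter was proved at places of good reduction by B.~Hassett and Yu.~Tschinkel \cite{HT}, following \cite{KMM}, and at all places only recently; see \cite{Wu}, its introduction, and \cite[Remark~2.3]{CT}. We do not use these results.

The analytic method of \cite{DGX,Wu} goes back to A.~Gournay \cite{Go} and S.~Donaldson. It grafts many small rational curves onto a continuous section. Like the smoothing of combs in \cite{KMM,GHS}, this meets an obstruction when $D\ne T$, because a node of a horizontal curve usually cannot be smoothed. For instance, the curve $xy=\eps$ does not lift to a solution of $dz=x\,dy$.

We also start from a continuous section, but we glue along circles. Given two solutions near a circle $|t|=1$, we join their values by a family of rational curves $\Phi_t$, and pass from one solution to the other by the map
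\[t\mapsto\Phi_t(t^N)\qquad(N\gg0).\]
As in Floquet theory, the linearized equation along this map is governed by a pencil of twisted operators $\cL_f+\alpha\omega$. An algebraic argument provides curves $f$ for which the pencil is surjective in the required range of $\alpha$.

\subsection{Organization}
Section~\ref{sec:conventions} introduces regular solutions and the special rational curves that we call walls. In Section~\ref{sec:plan}, Theorem~\ref{th:main} is deduced from four propositions, which are proved in Sections~\ref{sec:graph}--\ref{sec:glue}. Theorem~\ref{th:proj} is proved in Section~\ref{sec:proj}, and the two corollaries in Section~\ref{sec:examples}.

\section{Conventions}\label{sec:conventions}

\subsection{Coordinates and models}
Let $r$ and $q$ be the ranks of $D$ and $Q$. \emph{Adapted coordinates} on an affine open set $Y'\subset Y$ are an \'etale map $y=(u,z):Y'\to\mathbb A^r\times\mathbb A^q$ such that $du$ trivializes $D$. For a non-constant $t\in\F$, we can then write
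\[\omega=dz-A\,du-b\,dt.\]
A general linear projection gives adapted coordinates near any finite set of points of the scheme $Y$.

For a large finite set $S\subset X$, the equation extends to a smooth quasi-projective family $\cY\to X-S$ with connected fibers. If $D$ is bracket generating, we may assume that it is so on every fiber. Integral curves of local sections of $H$ show that $\Sol(\F_x)\ne\emptyset$ for $x\notin S$.

An \emph{analytic equation} over a Riemann surface $C$ is a holomorphic submersion $Z\to C$ together with a subbundle $H\subset T_Z$ that projects onto $T_C$. The symbols $T$, $D$, $Q$, $\omega$ keep their meaning, and solutions are holomorphic sections tangent to $H$. A horizontal curve in a fiber is a solution of a constant equation.

\subsection{Regular solutions}
The linearization of an equation along a solution $\gamma$ is given, in a local frame of $Q$, by
\[\cL_\gamma s=d(\omega(s))+d\omega(s,d\gamma)\qquad(s\in\gamma^*T).\]
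We often omit $\gamma^*$, and trivialize the $1$-forms on the base by a vector field. Since $\cL_\gamma(\phi s)=\phi\cL_\gamma s+\phi'\omega(s)$, the restriction of $\cL_\gamma$ to $D$ is $\cO$-linear, and $\nabla=\cL_\gamma\iota$ is a connection on $Q$ for any splitting $\iota:Q\to T$. Let $Q^{(c)}\subset Q$ be the $\cO$-span of $\nabla^j\cL_\gamma(D)$ for $0\le j\le c$. It does not depend on the choices.

We say that $\gamma$ is \emph{$c$-regular} at a point if $Q^{(c)}=Q$ there; this is an open condition on the $(c+1)$-jet of $\gamma$. It is \emph{regular} if at each point it is $c$-regular for some $c$. The same terms apply over $\F_x$. This is the controllability condition of control theory; for part (2) of the next lemma, compare \cite[Section~2.3.8]{Gr}.

\begin{lemma}\label{lm:regular}
\begin{enumerate}
\item The sheaf $Q'=\bigcup Q^{(c)}$ is a $\nabla$-invariant subbundle, and $\cL_\gamma s\equiv\nabla\omega(s)$ modulo $Q'$.
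\item Suppose $Q^{(c)}=Q$ over $\F_x$ or over an open Riemann surface. Then $\cL_\gamma R=1$ for a differential operator $R$ of order at most $c$.
\item A horizontal rational curve $f$ with $f^*T$ ample is regular, and $D$ is bracket generating at each of its points.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A coherent sheaf with a connection is locally free, and $s-\iota\omega(s)\in D$.

(2) Let $e\in D$ and $b=\cL_\gamma e$. For a function $\phi$,
\[\phi\nabla^jb=\cL_\gamma\Big((-1)^j\phi^{(j)}e+\iota\sum_{i<j}(-1)^i\phi^{(i)}\nabla^{j-1-i}b\Big).\]
It remains to write the identity map of $Q$ as a finite sum of maps $\theta\mapsto\lambda(\theta)\nabla^jb$ with $\lambda\in Q^\vee$ and $j\le c$.

(3) The bundle $Q/Q'$ is ample and has a connection, so it vanishes. If $f'=\sum\mu_i\xi_i$ in a local frame of $D$, then $\cL_f\xi=\sum\mu_i\omega([\xi_i,\xi])$ for any local vector field $\xi$. Hence $Q'$ lies in the span of the iterated brackets.
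\end{proof}

\subsection{Rational curves}\label{sec:curves}
Suppose that $\kk=\C$ and that the equation is rationally connected. Let $\cM$ be the scheme of maps $f$ from $\PP^1$ to the fibers of $\cY$ with $f^*T$ ample. Evaluation at $0$ and $\infty$ is a smooth morphism $\cM\to\cY\times_X\cY$. For $E=T$ or $Q$, the spaces
\[V(E)_f:=H^0(\PP^1,f^*E),\qquad V_0(E)_f:=H^0(\PP^1,f^*E(-0-\infty))\]
form vector bundles on $\cM$. Let $w$ be the coordinate on $\PP^1$, and identify $\Omega_{\PP^1}$ with $\cO(-0-\infty)$ by means of $dw/w$.

The horizontal curves are the zeroes of the section $e(f):=\omega(w\partial_wf)$ of $V_0(Q)$. The very free ones are the zeroes at which $e$ is transversal along the fibers of $\cM\to\cY\times_X\cY$, so they form a scheme that is smooth over $\cY\times_X\cY$. Hence
\[\cY^\vf:=\{f(0):f\text{ is a very free horizontal curve}\}\]
is a non-empty Zariski open subset of $\cY$. Denote its generic fiber by $Y^\vf$.

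\begin{definition}
A horizontal curve $f\in\cM$ is a \emph{wall} if
\[P_\alpha:=\cL_f+\alpha\omega:V_0(T)_f\to V_0(Q)_f\]
is surjective for all $\alpha\in\C$ with $|\alpha|\le3/4$.
\end{definition}

We also need a topological remark. For a dense Zariski open subset $W'$ of a smooth complex variety $W$, a \emph{meridian} is an element of $\pi_1(W')$ freely homotopic to the positively oriented boundary of a small holomorphic disk that crosses a divisorial component of $W-W'$ transversally at a general point.

\begin{lemma}\label{lm:loops}
Let $W$ be a smooth connected complex variety containing a rational curve $f$ with $f^*T_W$ ample. Then $\pi_1(W)$ is finite. If it is trivial, every element of $\pi_1(W')$ is a product of meridians.
\end{lemma}
\begin{proof}
The first claim is standard. The deformations of $f$ fixing $f(0)$ give a dominant map $\PP^1\times M\to W$ with $M$ smooth and connected. The image of its fundamental group has finite index, and it is trivial because $0\times M$ is contracted.

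Now let $\pi_1(W)=1$, so that the meridians generate the group $\pi_1(W')$. Let $\Pi$ be the monoid that they generate. A general deformation of $f$ meets $W-W'$ only transversally, at general points of divisorial components. It expresses $1$ as a product of meridians. Therefore, $\Pi$ contains the inverses of the meridians of the components that this curve meets. Let $W_1\subset W$ be the complement of the other divisorial components. Then $\Pi$ contains the kernel of $\pi_1(W')\to\pi_1(W_1)$. The group $\pi_1(W_1)$ is finite by the first claim, so the image of $\Pi$ in it is a subgroup. Hence $\Pi=\pi_1(W')$.
\end{proof}

\section{From local to global solutions}\label{sec:plan}

\subsection{Plan of proof}
In the following propositions, and in Sections~\ref{sec:graph}--\ref{sec:glue}, the ground field is $\C$ unless we say otherwise, and the equation on $Y$ is rationally connected.

A \emph{graph} in a Riemann surface is a connected compact set that is a finite union of disjoint points and smooth closed disks (\emph{nodes}), and of at least one smooth arc (\emph{edges}); the edges meet the nodes and one another exactly at their ends.

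\begin{proposition}\label{prop:graph}
Let $Z\to C$ be an analytic equation, $t$ a holomorphic function on $C$ without critical points, and $\Gamma\subset C$ a graph. Let $v\in H$ and $\xi_1,\dots,\xi_r\in D$ be holomorphic vector fields on $Z$ such that $dt(v)=1$ and the $\xi_j$ are bracket generating in the fibers over the edges. Let $\sigma:\Gamma\to Z$ be a continuous section whose restriction to each disk is an integral curve of a field $v+\sum c_j\xi_j$ with constant $c_j$. Then $\sigma$ is a uniform limit on $\Gamma$ of regular solutions defined on neighborhoods of $\Gamma$.
\end{proposition}

Taking for $\Gamma$ a short arc, we see that the values at $x$ of germs of regular solutions are dense in every fiber $\cY_x$.

The next proposition removes the singularity of the equation near a formal solution.

\begin{proposition}\label{prop:chart}
Let $t\in\F$ be a local coordinate at $x$, let $\cN\subset Y(\F_x)$ be an open set containing a solution, and let $Y'\subset Y$ be a non-empty affine open set with adapted coordinates. There exist a disk $\Delta\ni x$, a ball $\BB\subset\C^n$, and an open embedding $\psi:(\Delta-x)\times\BB\to\cY$ over $\Delta-x$ such that
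\begin{enumerate}
\item Functions on $Y'$ and sections of $T$ over $Y'$ pull back to meromorphic ones on $\Delta\times\BB$, with poles only over $x$;
\item Every germ at $x$ of a holomorphic map to $\BB$ defines a point of $\cN$;
\item $\psi^*H$ extends to an analytic equation on $\Delta\times\BB$;
\item Some $v_x\in H^0(Y',H)$ with $dt(v_x)=1$ extends holomorphically to $\Delta\times\BB$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:wall}
Every point of $\cY^\vf$ equals $f(\infty)$ for some wall $f$.
\end{proposition}

\begin{proposition}\label{prop:glue}
One can assign to each wall $f$ a neighborhood $O_f\subset\cY\times_X\cY$ of $(f(0),f(\infty))$ so that the following holds. Let $Z\supset\cY$ be an extension of the equation to an analytic equation over $X$. Let $X_1,\dots,X_l\subset X-S$ be disjoint closed disks, each given by $|t_i|\le1$ for a holomorphic coordinate $t_i$ on its neighborhood, and let $X_0$ be the closure of their complement. Let $\gamma_i$ be a regular solution near $X_i$, for $i=0,\dots,l$. Suppose that for each $i>0$, the pair $(\gamma_i,\gamma_0)$ maps $\partial X_i$ into one of the sets $O_f$. Then $Z$ has a solution over all of $X$.
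\end{proposition}

\subsection{Proof of Theorem~\ref{th:main}}
We may suppose that all $\Sol(\F_x)$ are non-empty. We are given local solutions at the points of a finite set $S$, which we are free to enlarge, and must approximate them to a given order.

These data and a very free horizontal curve are defined over a countable algebraically closed field $\kk_0\subset\kk$, which we embed in $\C$. A solution over $\C(X)$ spreads out over a finitely generated $\kk_0$-algebra. The approximation conditions are equalities between finitely many Laurent coefficients, so a general specialization to $\kk_0$ preserves them. We therefore assume that $\kk=\C$.

Enlarge $S\ne\emptyset$ so that $\cY$ and $\cY^\vf$ are topologically locally trivial over $X-S$ \cite{Ve}. The fibers of $\cY$ are simply connected. Indeed, their fundamental group is finite by Lemma~\ref{lm:loops}, and a very general fiber is isomorphic to $Y_{\overline\F}$ as a scheme.

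\smallskip
{\it Step 1: a model without singularities.}
Choose $Y'$ with adapted coordinates that contains the generic points of the divisorial components of $Y-Y^\vf$. Choose $t\in\F$ such that $t-t(x)$ is a local coordinate at each $x\in S$. Apply Proposition~\ref{prop:chart} to the prescribed neighborhoods $\cN_x$ of the local solutions, and attach the charts $\Delta\times\BB$ to $\cY$. The result is an analytic equation $Z\to X$. A global solution of $Z$ is meromorphic at $S$, hence algebraic, and it lies in every $\cN_x$. It suffices to find one.

Put $v=\sum a_xv_x$, where $a_x\in\F$ vanishes to high order on $S-x$ and $\sum a_x=1$. Let $\xi_1,\dots,\xi_r$ be a frame of $D$ on $Y'$, multiplied by a non-zero function that vanishes to high order on $S$. These fields are holomorphic on the charts. Let $X'\supset S$ be a small Zariski open subset of $X$, and let $Z'\subset Z|_{X'}$ be the union of the fibers over $S$ and of a model of $Y'$ over $X'-S$. Proposition~\ref{prop:graph} applies to $Z'\to X'$ for graphs whose edges avoid $S$.

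\smallskip
{\it Step 2: a continuous section.}
Over a small closed disk around each $x\in S$, choose an integral curve of $v$ whose boundary lies in $\cY^\vf$; a general curve and a general radius will do. Let $\Delta_0$ be a small disk around a general point of $X'$. The fibers of $\cY^\vf$ are connected, so these curves extend to a continuous section over the complement of $\Delta_0$, with values in $\cY^\vf$ outside the disks. By Lemma~\ref{lm:loops}, its restriction to $\partial\Delta_0$ is homotopic to a product of meridians of a fiber of $\cY^\vf\subset\cY$.

A general point of each branch of the divisorial part of $\cY-\cY^\vf$ over $\Delta_0$ belongs to $Z'$. Some $\xi_j$ is transversal to the branch there, since $D$ is bracket generating, and so is $v+c\xi_j$ for a suitable constant $c$. Thus each meridian in the product is represented by the boundary of an integral curve of such a field over a tiny disk in $\Delta_0$. Choose these disks disjoint; the section then extends over the rest of $\Delta_0$. We obtain a continuous section $\sigma:X\to Z$ and finitely many disjoint closed disks, on which $\sigma$ has the form required in Proposition~\ref{prop:graph}, such that $\sigma$ maps the closure $\Sigma$ of their complement into $\cY^\vf$.

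\smallskip
{\it Step 3: cutting and gluing.}
For $x\in\Sigma$, Proposition~\ref{prop:wall} gives a wall $f$ with $f(\infty)=\sigma(x)$. There is a germ $\gamma$ of a regular solution with $\gamma(x)$ close to $f(0)$, so $(\gamma,\sigma)$ takes values in $O_f$ near $x$. Triangulate $\Sigma$ so finely that such a solution $\gamma_i$ and such a wall $f_i$ exist on a neighborhood of the $i$-th closed triangle. Let $\Gamma$ be the union of the disks and the $1$-skeleton. By general position, we may assume that $\Gamma\subset X'$ and, after a small change of $\sigma$ outside the disks, that $\sigma(\Gamma)\subset Z'$.

Proposition~\ref{prop:graph} yields a regular solution $\gamma_0$ near $\Gamma$ such that $(\gamma_i,\gamma_0)$ maps the boundary of the $i$-th triangle into $O_{f_i}$. Identify the open triangle conformally with a disk, and let $X_i$ be a slightly smaller concentric disk. The hypotheses of Proposition~\ref{prop:glue} are satisfied, and the theorem follows. \qed

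\section{Solutions near a graph}\label{sec:graph}

We prove Proposition~\ref{prop:graph}. The argument follows the period method used for Legendrian curves in \cite{AFL}. We need the Chow--Rashevskii theorem in the following form \cite{Su}: if vector fields $\xi_j$ are bracket generating on a connected manifold, any two points are joined by a composition of their flows, which can be chosen so that the endpoint depends submersively on the times. We use complex times.

A tuple $\mu=(\mu_j)$ of continuous functions on $\Gamma$, holomorphic inside the disks, defines the differential equation
\begin{equation}\label{eq:control}
d\gamma/dt=v+\textstyle\sum_j\mu_j\xi_j.
\end{equation}
Choose such a tuple $\mu^0$ equal to $(c_j)$ on each disk, and a neighborhood $O$ of $\sigma(\Gamma)$. Over an edge, we can travel inside $O$ from the initial value of $\sigma$ to its final value by alternating two moves: following \eqref{eq:control} with $\mu=\mu^0$ over a short subarc, and applying a composition of flows $\exp(s_\nu\xi_{j_\nu})$ in the fiber over an interior point. We arrange that the endpoint depends submersively on $s=(s_\nu)$.

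Replace each flow by a summand $s_\nu\phi_\nu$ in $\mu_{j_\nu}$. Here the $\phi_\nu$ are bump functions with $\int\phi_\nu dt=1$ on consecutive tiny subarcs. As the subarcs shrink, the trajectories converge to the broken ones, locally uniformly in $s$. Having fixed the $\phi_\nu$, approximate them and $\mu^0$ uniformly on $\Gamma$ by functions holomorphic near $\Gamma$, using the Mergelyan--Bishop theorem \cite{FFW}.

Now solve \eqref{eq:control} on each node, starting from the value of $\sigma$ at its center, and continue along each edge from its initial node. The collection of mismatches at the final ends of the edges is a holomorphic function of $s$. It is uniformly close to a submersion that has a zero, so it has a nearby zero at which it is submersive. For this value of $s$, we get a solution $\gamma$ near $\Gamma$ with $\gamma(\Gamma)\subset O$.

The derivatives of the trajectories with respect to $s$ are killed by $\cL_\gamma$ and vanish at the centers of the nodes. By Lemma~\ref{lm:regular}(1), their images in $Q/Q'$ vanish identically. Since the mismatch is submersive, $Q'=Q$, and $\gamma$ is regular. \qed

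\section{Solutions on the formal disk}\label{sec:formal}

This section contains the proof of Proposition~\ref{prop:chart}. Put $\K=\F_x=\kk((t))$ and $\OO=\kk[[t]]$.

\subsection{Perturbation of formal solutions}
Let $\hat\sigma\in\Sol(\K)$ have adapted coordinates $\hat y=(\hat u,\hat z)$. On an adic neighborhood of $\hat\sigma$, regular functions are convergent power series in $y-\hat y$. The first lemma holds for any $\kk$.

\begin{lemma}\label{lm:perturb}
Fix a section $\nu$ of $Q\otimes\Omega_{\F/\kk}$ near $\hat\sigma$, and an integer $m$. For $m'$ large and any $\eta\in t^{m'}\OO^r$, $a\in t^{m'}\OO$, the equation defined by $\omega+a\nu$ has a solution near $\hat\sigma$ with $u=\hat u+\eta$ and $z\equiv\hat z$ modulo $t^m$. The same $m'$ works over any extension of $\kk$.
\end{lemma}
\begin{proof}
The equation for $\zeta=z-\hat z$ has the form $\nabla\zeta=\Psi(\zeta)$, where $\nabla$ is a connection on $\K^q$, and each term of the series $\Psi$ either involves $\eta$, $\eta'$, or $a$, or has degree at least two in $\zeta$. A cyclic vector turns $\nabla$ into a scalar operator, which sends $t^j$ to $p(j)t^{j+e}$ plus higher terms, for a non-zero polynomial $p$. Hence $\nabla$ has a right inverse on a small lattice that lowers the order of vanishing by a bounded amount. Its composition with $\Psi$ is a contraction of $t^m\OO^q$ if $m'\gg m\gg0$.
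\end{proof}

\begin{lemma}\label{lm:generic}
The solution $\hat\sigma$ is a limit of regular solutions that lie over the generic point of $Y$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lm:perturb} with $a=0$, taking the coefficients of $\eta$ algebraically independent over the field generated by those of $\hat u$. Let $\sigma$ be the resulting solution. Then $u$ satisfies no differential polynomial over $\C$. Indeed, from some index on, its coefficients are independent over the field generated by the earlier ones and by the coefficients of the polynomial. The polynomial would then vanish on all Laurent polynomials with the same initial part, whose jets at $t=1$ are arbitrary.

Put $L_j=\F(\sigma,u',\dots,u^{(j)})\subset\K$. The transcendence degree of $L_j$ over $\C$ is at least $r(j+1)$, and $L_j'\subset L_{j+1}$. If the components of $u^{(j+1)}$ were algebraically dependent over $L_j$ for some $j$, differentiation would give the same for all larger $j$, and the transcendence degree would be at most $(r-1)j+\mathrm{const}$. So $u',u'',\dots$ are algebraically independent over $\F(\sigma)$.

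Let $\xi_i$ be the frame of $D$ dual to $du$, and let $v=\partial_t+b\partial_z$. If a function $\phi$ vanishes at $\sigma$, then
\[0=(v\phi)(\sigma)+\textstyle\sum_iu_i'\,(\xi_i\phi)(\sigma),\]
and therefore all $\xi_i\phi$ vanish at $\sigma$. The ideal of $\sigma$ is thus stable under $D$, hence under $T$, hence zero. Consequently, no non-zero polynomial in $u',u'',\dots$ with coefficients in $\F(Y)$ vanishes at $\sigma$. Failure of $c$-regularity is the vanishing of some such polynomials. For large $c$ they are not all zero, since regular germs exist by Proposition~\ref{prop:graph}.
\end{proof}

\subsection{A lattice of infinitesimal solutions}
We may now assume that $\hat\sigma\in\cN$ is regular and lies in $Y'(\K)$. Use the coordinates on $Y'$ to identify $\hat\sigma^*T$ with $\K^n$, and write $\cL=\cL_{\hat\sigma}$. In the rest of this section, $c$ denotes constants that do not depend on the integer $M$.

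\begin{lemma}\label{lm:lattice}
For every $M$, there is $g\in\mathrm{GL}_n(\K)$ such that
\[\cL g=0,\qquad g=O(t^{M-c}),\qquad g^{-1}=O(t^{-M-c}).\]
\end{lemma}
\begin{proof}
Let $R$ be as in Lemma~\ref{lm:regular}(2). The operator $\Pi=1-R\cL$ takes values in $\ker\cL$. If a covector $\lambda$ kills its image, then $\lambda=(\lambda R)\cL$. The symbol of $\cL$ is surjective, so the right-hand side has positive order unless it is zero. Thus $\lambda=0$, and the vectors $\Pi(t^me_i)$, $m\in\mathbb Z$, span $\K^n$.

Each $t^{-m}\Pi(t^me_i)$ is a polynomial in $m$ with coefficients in $\K^n$. For some $i_1,\dots,i_n$, the determinant of the vectors $t^{-m_j}\Pi(t^{m_j}e_{i_j})$ is therefore a non-zero polynomial in $m_1,\dots,m_n$. Its lowest coefficient in $t$ is a non-zero complex polynomial, of degree $d$, say. It is non-zero at some integer point with $M\le m_j\le M+d$. Take the $\Pi(t^{m_j}e_{i_j})$ as the columns of $g$.
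\end{proof}

\subsection{Proof of Proposition~\ref{prop:chart}}
Present $Y'$ in $\mathbb A^n\times\mathbb A^l$ by $l$ equations $\phi(y,y^+)=0$ with $\partial\phi/\partial y^+$ invertible. Take $M$ large and even. Truncating at order $3M$, replace $\hat y$, $\hat y^+$, and $g$ by Laurent polynomials $p$, $p^+$, and $g$. Substitute
\[y=p+g\zeta,\qquad y^+=p^++t^{M/2}\zeta^+.\]
After multiplication by $t^{-M/2}$ and by the inverse of $\partial\phi/\partial y^+$ at $(p,p^+)$, the equations become $\zeta^++O(t)=0$. They determine $\zeta^+$ as a holomorphic function of $(t,\zeta)\in\Delta\times\BB$. This defines $\psi$, with properties (1) and (2).

Write $\omega=a(y)dy-b(y)dt$, where $a=(-A,1)$. Let $\partial$ be the derivative with respect to $t$ at fixed $\zeta$. Taylor expansion at $\hat\sigma$ gives
\[\omega(\partial_\zeta)=a(\hat\sigma)g+O(t^{2M-c}),\qquad
\omega(\partial)=(\cL g)\zeta+O(t^{2M-c})=O(t^{2M-c}).\]
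Choose $h\in\mathrm{GL}_q(\F)$ with $h\OO^q=a(\hat\sigma)g\OO^n$; then $h^{-1}=O(t^{-M-c})$. The form $h^{-1}\omega$ is holomorphic on $\Delta\times\BB$, and at $t=0$ it has rank $q$ on the vertical vectors. This proves (3).

Finally, $\partial=\partial_t+(p'+g'g^{-1}(y-p))\partial_y$ is an algebraic vector field on $Y'$. The field $v_x=\partial-\omega(\partial)\partial_z$ lies in $H$, and it equals $\partial+O(t^{M-c})$ in the coordinates $(t,\zeta)$. This proves (4). \qed

\section{Construction of walls}\label{sec:wall}

Here we prove Proposition~\ref{prop:wall}. We work in one fiber of $\cY$, and start from a very free horizontal curve $f$.

\subsection{Curves that are free to high order}
Call a horizontal curve $g$ \emph{$\ell$-free} if $g^*T(-\ell)$ is globally generated and
\[\cL_g:H^0(g^*T(-\ell\cdot0))\to H^0(g^*Q\otimes\Omega(-(\ell-1)\cdot0))\]
is surjective. This is an open condition.

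\begin{lemma}\label{lm:cover}
Given $\ell\ge1$, the curve $g_0(z)=f(z^M)$ is $\ell$-free for every large prime $M$.
\end{lemma}
\begin{proof}
The pencil $P_\alpha$ of $f$ is surjective for $\alpha=0$, hence for all but finitely many $\alpha$. If $M>\ell$ is a large prime, it is surjective for $\alpha=j/M$, $0\le j<M$. Clearly, $g_0^*T(-\ell)$ is globally generated.

Put $w=z^M$, and decompose sections by the characters of the deck group. The target of $\cL_{g_0}$ is spanned by the forms $z^j\theta(w)dw/w$, where $0\le j<M$ and $\theta\in V(Q)_f$ vanishes at $\infty$, and also at $0$ if $j<\ell$. The source contains the sections $z^js(w)$, where $s\in V(T)_f$ obeys the same conditions. We have
\[\cL_{g_0}(z^js)=z^j\Big(\cL_fs+\frac jM\omega(s)\frac{dw}w\Big).\]
On the sections that vanish at $0$, this is $P_{j/M}$. For $j\ge\ell$, it acts on the values at $0$ by $(j/M)\omega$. Both maps are surjective.
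\end{proof}

\begin{lemma}\label{lm:jet}
For some $c$, there is a $(2c+4)$-free horizontal curve $g$ that is $c$-regular at $0$ and satisfies $g(0)=f(0)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lm:regular}(3), $f$ is $c$-regular at $0$ for some $c$. Put $\ell=2c+4$, and take $g_0$ as in Lemma~\ref{lm:cover}. The pairs $(\lambda,g)$ with $\lambda\in\C$ and $g(z)\equiv f(\lambda z)$ modulo $z^\ell$ form a space that is smooth over $\C$ at $(0,g_0)$. On it, $g^*\omega$ is a section of the bundle with fiber $H^0(g^*Q\otimes\Omega(-(\ell-1)\cdot0))$, and its derivative with respect to $g$ at $(0,g_0)$ is surjective. So it has a zero near $(0,g_0)$ with $\lambda\ne0$. This curve is $\ell$-free, and it has the $(c+1)$-jet of a reparametrization of $f$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:wall}}
The idea is that the twist by $\alpha$ disappears when the two marked points collide. Let $g$ be as in Lemma~\ref{lm:jet}, and let $R$ be a right inverse of $\cL_g$ of order at most $c$ near $z=0$. For small $b$, let $I$ be the ideal of the divisor $0+b$, and put $w=z/(z-b)$. The operators
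\[\cL_\alpha=w^{-\alpha}\cL_gw^\alpha,\qquad R_\alpha=w^{-\alpha}Rw^\alpha\]
are obtained by replacing $\partial_z$ with $\partial_z-\alpha b/(z(z-b))$. This operator maps $I^j$ to $I^{j-1}$, holomorphically in $(b,\alpha)$, and it equals $\partial_z$ when $b=0$. Put
\[W_{b,\alpha}:=\{(s,\theta)\in H^0(IT)\times H^0(I^{c+1}Q\otimes\Omega):s\equiv R_\alpha\theta\bmod I^{c+2}\}.\]
These spaces form a vector bundle, since $H^1(I^{c+2}T)=0$. The identity $\cL_\alpha R_\alpha=1$ shows that $(s,\theta)\mapsto\cL_\alpha s$ is a map
\begin{equation}\label{eq:collide}
W_{b,\alpha}\to H^0(I^{c+1}Q\otimes\Omega).
\end{equation}
It is surjective for $b=0$. Indeed, given $\theta$, choose a global section $s\equiv R\theta$ modulo $z^{2c+4}$. Then $\theta-\cL_gs$ vanishes to order $2c+3$ at $0$, so it is the image of a section that vanishes to order $2c+4$.

By compactness, there is $b\ne0$ such that \eqref{eq:collide} is surjective for all $|\alpha|\le3/4$. For these $\alpha$, the map
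\[\cL_\alpha:IT/I^{c+2}T\to(Q/I^{c+1}Q)\otimes\Omega\]
is also surjective: on the leading coefficient of a section that vanishes to order $j\ge1$, it acts by $(j+\alpha)\omega$ at $0$ and by $(j-\alpha)\omega$ at $b$. Hence $\cL_\alpha:H^0(IT)\to H^0(Q\otimes\Omega)$ is surjective. Thus $g$, parametrized by $1/w$, is a wall, and its value at $\infty$ is $f(0)$. \qed

\section{Gluing along circles}\label{sec:glue}

This section is devoted to Proposition~\ref{prop:glue}. Throughout, $N$ is a large even integer. The letter $C$ denotes constants independent of $N$, and $\eps$ denotes quantities that are $O(e^{-\kappa N})$ for some $\kappa>0$. Put
\[\sfA_a:=\{t\in\C:|\log|t||<a\},\qquad\rho(t):=e^{N|\log|t||/2},\qquad\vartheta:=N^{-1}t\partial_t,\]
and $\|u\|_a:=\sup_{\sfA_a}|u|/\rho$.

\subsection{The neighborhood $O_f$}
On a neighborhood $U\subset\cM$ of a wall $f$, choose holomorphic splittings of the evaluation maps,
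\begin{equation}\label{eq:split}
V(E)_\Phi=E_{\Phi(0)}\oplus V_0(E)_\Phi\oplus E_{\Phi(\infty)}\qquad(E=T,Q),
\end{equation}
and trivializations of $V(E)$ in which $V_0(E)$ is constant. For $\Phi\in U$, let $p_\Phi$ and $\omega_\Phi$ be the maps $V_0(T)\to V_0(Q)$ induced by the derivative of $e$ (see Section~\ref{sec:curves}) and by $\omega$. Thus $P_\alpha=p_f+\alpha\omega_f$.

\begin{lemma}\label{lm:pencil}
If $U$ is small enough, the following holds for every $\delta>0$. Let $\Phi:\sfA_{4\delta}\to U$ be holomorphic, and let $\cA=p_\Phi+\omega_\Phi\vartheta+O(N^{-1})$, where the last term is a holomorphic matrix. For $N$ large and any holomorphic $u:\sfA_{4\delta}\to V_0(Q)$, there is a holomorphic $s:\sfA_{3\delta}\to V_0(T)$ with
\[\|s\|_{3\delta}\le C\|u\|_{4\delta},\qquad\|\cA s-u\|_{3\delta}\le\eps\|u\|_{4\delta}.\]
\end{lemma}
\begin{proof}
Cauchy's estimate on disks of radius $2j$ in the coordinate $N\log t$ gives
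\[\|\vartheta^ju\|_{a-2j/N}\le j!\,e^j(2j)^{-j}\|u\|_a\le3(j+1)2^{-j}\|u\|_a.\]
The pencil $P_\alpha$ has a holomorphic right inverse near the disk $|\alpha|\le3/4$. Truncate its Taylor series to a polynomial $R(\alpha)$ of large degree $d$. Then $P_\alpha R(\alpha)=1+\sum E_j\alpha^j$ with $\|E_j\|\le\eta(4/3)^j$, where $\eta$ is as small as we like. Since $\sum(j+1)(2/3)^j$ converges, we can arrange that $\sum E_j\vartheta^j$ has norm at most $1/4$ from $\|\cdot\|_a$ to $\|\cdot\|_{a-(2d+2)/N}$. For $U$ small and $N$ large, $\cA R(\vartheta)-1$ has norm at most $1/2$ between the same spaces. Take the first $\lfloor\delta N/(2d+2)\rfloor$ terms of the Neumann series.
\end{proof}

Fix such a set $U$. Since $P_0$ is surjective, $\Phi\mapsto(\Phi(0),\Phi(\infty),e(\Phi))$ is a submersion at $f$. Choose a holomorphic section $\Psi$ of it through $f$, with values in $U$, defined on the product of a neighborhood $O_f$ of $(f(0),f(\infty))$ and a ball in $V_0(Q)$.

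\subsection{An approximate solution}
Suppose we are in the situation of Proposition~\ref{prop:glue}. We describe the constructions near one circle $\partial X_i$, writing $t=t_i$; they are carried out near each circle. Choose $\delta>0$ such that the closures of the annuli $\sfA_{6\delta}$ are disjoint and are mapped by $(\gamma_i,\gamma_0)$ into the corresponding sets $O_f$.

For a holomorphic section $\Phi$ of $U$ over the annulus, put
\[\cE(\Phi):=\omega(w\partial_w\Phi+\vartheta\Phi)=e(\Phi)+\omega(\vartheta\Phi)\in V(Q).\]
The vector field $w\partial_w+\vartheta$ is tangent to the curve $w=t^N$. Define recursively
\[\Phi^{(0)}=\Psi(\gamma_i,\gamma_0,0),\qquad\Phi^{(j+1)}=\Psi\big(\gamma_i,\gamma_0,-\omega(\vartheta\Phi^{(j)})\big).\]
The last argument lies in $V_0(Q)$ because $\gamma_i$ and $\gamma_0$ are solutions. These maps are holomorphic in $(t,N^{-1})$, and by induction $\Phi^{(j)}-\Phi^{(j-1)}=O(N^{-j})$. Fix an integer $m$, to be specified at the end, and put $\Phi=\Phi^{(m)}$. Then
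\begin{equation}\label{eq:residual}
\cE(\Phi)\in V_0(Q),\qquad\cE(\Phi)=O(N^{-m}).
\end{equation}
From now on, constants and the lower bound on $N$ may depend on $m$, but exponents denoted by $c$ do not.

Let $\cA:V(T)\to V(Q)$ be the linearization of $\cE$ at $\Phi$, in the chosen trivializations. On the values at $w=0$ and $w=\infty$, the operator $N\cA\,dt/t$ induces $\cL_{\gamma_i}$ and $\cL_{\gamma_0}$. The restriction of $\cA$ to $V_0(T)$ has the form considered in Lemma~\ref{lm:pencil}.

Let $\chi$ be a smooth function with values in $[0,1]$, equal to $1$ on $\sfA_\delta$ and to $0$ outside $\sfA_{2\delta}$. Define $w_N(t)\in\PP^1$ by
\[w_N=\chi t^N\quad(|t|\le1),\qquad1/w_N=\chi t^{-N}\quad(|t|\ge1).\]
Let $\sigma_0:X\to Z$ be the smooth section equal to $\Phi_t(w_N(t))$ on the annuli, and to the given solutions elsewhere. It lies in a compact set independent of $N$, and
\[|d\sigma_0|\le CN,\qquad|\db\sigma_0|\le\eps,\qquad|\omega(\partial\sigma_0)|\le CN^{1-m}.\]

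\subsection{The equations near $\sigma_0$}
We use fiberwise holomorphic coordinates, as in \cite{DGX}. For nearby points $z,z'$ of one fiber of $Z$, a partition of unity in $z$ provides $\ell(z,z')\in T_z$ and $\tau(z,z'):Q_{z'}\to Q_z$ that are smooth in both variables and holomorphic in $z'$, with $\ell=0$, $\partial_{z'}\ell=1$, and $\tau=1$ on the diagonal. A section $\sigma$ near $\sigma_0$ is described by $\zeta=\ell(\sigma_0,\sigma)\in\sigma_0^*T$. Put
\[J(\zeta):=\partial_{z'}\ell(\sigma_0,\sigma)\,\db\sigma,\qquad\Theta(\zeta):=\tau(\sigma_0,\sigma)\,\omega(\partial\sigma).\]
We have to solve $J(\zeta)=\Theta(\zeta)=0$.

Fix metrics on $X$, $T$, and $Q$, and use the pullbacks of the Chern connections to define $\db$ and the Sobolev norms. By Kato's inequality, the embedding $W^{1,4}\subset C^0$ is bounded uniformly in $N$. The expressions $J$ and $\Theta$ are affine in $\nabla\zeta$, with coefficients that are holomorphic in $\zeta$ and of size $O(N)$. They are therefore holomorphic maps from a ball of fixed radius in $W^{1,4}$ to $L^4$, with first and second derivatives $O(N)$. A computation in a chart shows that $J'(0)=\db+O(|\db\sigma_0|)$.

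If $\zeta$ is small, $J(\zeta)=0$, and $\theta=\Theta(\zeta)$, then
\begin{equation}\label{eq:defect}
\|\theta\|_{W^{1,4}}\le N^c\|\theta\|_{L^4},\qquad
\|\db\theta\|_{L^4}\le N^c(\|\zeta\|_{W^{1,4}}+\eps)\|\theta\|_{L^4}.
\end{equation}
Indeed, on a disk of radius $1/(CN)$, both $\sigma$ and $\sigma_0$ lie in one chart, where $\sigma^*\omega$ is a holomorphic vector function. Apply Cauchy's estimates to it, and note that the gradient of the matrix $\tau(\sigma_0,\sigma)$ is $O(N|\zeta|+|\nabla\zeta|)$.

\subsection{The linear problem}

\begin{lemma}\label{lm:linear}
\begin{enumerate}
\item $J'(0)$ has a right inverse of norm at most $N^c$.
\item For every $\theta\in W^{1,4}(\sigma_0^*Q\otimes\Omega_X)$, there is $s\in W^{1,4}(\sigma_0^*T)$ such that $\|s\|_{W^{1,4}}\le N^c\|\theta\|_{W^{1,4}}$ and
\[\|J'(0)s\|_{L^4}+\|\Theta'(0)s-\theta\|_{L^4}\le N^c\big(\|\db\theta\|_{L^4}+N^{-m}\|\theta\|_{W^{1,4}}\big).\]
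\end{enumerate}
\end{lemma}

\begin{proof}
For $a\le6\delta$, let $\hat X_a$ be the disjoint union of two kinds of sheets: the pieces $X_i$ ($i\ge0$), each enlarged by the adjacent annuli $\sfA_a$, and the annuli $\sfA_a$ themselves. For $E=T$ or $Q\otimes\Omega_X$, let $\hat E$ be the bundle equal to $\gamma_i^*E$ on the former sheets and to $V_0(E)$ on the latter. Thanks to the trivializations, it does not depend on $N$. By \eqref{eq:split}, a section of $\hat E$ on the three sheets over an annulus is a section of $V(E)$ along $\Phi$. Extend $\rho$ to $\hat X_a$ by making it $1$ on each piece $X_i$, and $\rho(t)$ elsewhere; define $\|\cdot\|_a$ as before. The sheets are open Riemann surfaces, so $\db$ has a bounded right inverse $\sfK:L^4\to W^{1,4}$ on $\hat X_{5\delta}$.

Evaluation at $w=w_N(t)$ defines a map $\res$ from sections of $\hat E$ to sections of $\sigma_0^*E$, for $a>2\delta$. On each sheet it is a bundle map, and
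\begin{equation}\label{eq:res}
|\res|\le C\rho^{-2},\qquad|\nabla\res|\le CN\rho^{-2},\qquad|\db\res|\le\eps\rho^{-1}.
\end{equation}
To see this, note that wherever $\rho>1$ on a sheet, the corresponding summand of \eqref{eq:split} vanishes at the point $0$ or $\infty$ that $w_N$ approaches, and that $w_N$ is holomorphic on $\sfA_\delta$. Since $\Phi_t^*E$ is globally generated, $\res$ is uniformly surjective over each point of $X$. Thus $\res^\dagger=\res^*(\res\res^*)^{-1}$ is a bounded right inverse with derivative $O(N)$. We have $J'(0)\res\sfK\res^\dagger=1+\eps$, which proves (1).

For (2), normalize $\|\theta\|_{W^{1,4}}=1$.

\smallskip
{\it Step 1: extension.} We construct a holomorphic section $u$ of $\hat E$, for $E=Q\otimes\Omega_X$, with
\begin{equation}\label{eq:extension}
\|u\|_{5\delta}\le CN,\qquad|\res u-\theta|\le C\|\db\theta\|_{L^4}+\eps.
\end{equation}
Put $u_1=\res^\dagger\theta$. Then $\|\db u_1\|_{L^4}\le CN$ and $\res\db u_1=\db\theta+\eps$. Evaluation at $w_N$ and at $t^N$ differ by $\eps$. So $\db u_1=\eta_1+\eta_2$, where $\|\eta_1\|_{L^4}\le C\|\db\theta\|_{L^4}+\eps$, while $\eta_2$ is supported over the annuli and, as a form with values in $V(E)$, vanishes at $w=t^N$. Write
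\[\eta_2=(w-t^N)t^{-N/2}\beta,\]
where $\beta$ takes values in the sections that vanish at $w=\infty$. Multiplication by $(w-t^N)t^{-N/2}$ scales the norms by a factor comparable to $\rho(t)\ge1$, so $\|\beta\|_{L^4}\le CN$. Solve $\db b=\beta$ on $\sfA_{5\delta}$ with $|b|\le CN$, and put
\[u_2=(w-t^N)t^{-N/2}b.\]
Then $|u_2|\le CN\rho(t)$. The value of $u_2$ at $w=0$ is $O(N|t|^{N/2})$; multiply it by $\chi$ for $|t|\le1$ and extend it by zero to $X_i$. Treat the value at $w=\infty$, which is $O(N|t|^{-N/2})$, in the same way for $|t|\ge1$. This gives a section $u_2$ of $\hat E$ with $\|u_2\|_{5\delta}\le CN$, $|\res u_2|\le\eps$, and $\|\db u_2-\eta_2\|_{L^4}\le\eps$. Now $u=(1-\sfK\db)(u_1-u_2)$ satisfies \eqref{eq:extension}.

\smallskip
{\it Step 2: solution.} Let $\hat\cL$ act on sections of $\hat T$ by $\cL_{\gamma_i}$ on the sheets of the first kind, and by $N\cA\,dt/t$ over the annuli; the two prescriptions are compatible. On the sheets of the first kind, apply the right inverses of Lemma~\ref{lm:regular}(2) to $u$. These are fixed differential operators, and $\log\rho$ is $CN$-Lipschitz, so Cauchy's estimates lose only a factor $N^c$. The remaining error takes values in $V_0(Q)$, and its norm $\|\cdot\|_{4\delta}$ is at most $N^c$. Applying Lemma~\ref{lm:pencil} to it, we obtain a holomorphic section $\hat s$ of $\hat T$ with
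\[\|\hat s\|_{3\delta}\le N^c,\qquad\|\hat\cL\hat s-u\|_{3\delta}\le\eps.\]

\smallskip
{\it Step 3: restriction.} Put $s=\res\hat s$. By \eqref{eq:res}, $\|s\|_{W^{1,4}}\le N^c$ and $|J'(0)s|\le\eps$. It remains to check that
\begin{equation}\label{eq:compare}
|\Theta'(0)s-\res\hat\cL\hat s|\le CN^{1-m}\|\hat s\|_{3\delta}.
\end{equation}
Outside the annuli the difference is zero. Locally on an annulus, choose a holomorphic family $\Phi^\lambda$ of sections of $U$ with $\Phi^0=\Phi$ and velocity $\hat s$. The sections $\sigma^\lambda=\Phi^\lambda(w_N)$ have velocity $s$, and
\[\omega(t\partial_t\sigma^\lambda)=N\cE(\Phi^\lambda)(w_N)+\omega(d\Phi^\lambda(k)),\qquad k:=(t\partial_tw_N-Nw_N)\partial_w.\]
Apply $\tau(\sigma_0,\sigma^\lambda)$ and differentiate at $\lambda=0$. The first summand gives $\res\hat\cL\hat s$, plus a term caused by the difference between $\tau$ and the trivialization of $V(Q)$. This term is bilinear in $\hat s(t)$ and $\cE(\Phi)$, and by \eqref{eq:residual} it vanishes at $w=0,\infty$. It is therefore $O(N^{1-m}\rho(t)^{-2}|\hat s(t)|)$. The second summand gives $O(|k||\hat s(t)|)$, where $k$ vanishes on $\sfA_\delta$ and is $O(\rho(t)^{-2})$ in the spherical metric. Since $|\hat s(t)|\le C\rho(t)\|\hat s\|_{3\delta}$, we get \eqref{eq:compare}.
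\end{proof}

\subsection{Proof of Proposition~\ref{prop:glue}}
Choose an integer $c$ such that $\Lambda=N^c$ serves in \eqref{eq:defect} and in Lemma~\ref{lm:linear}, and bounds the first two derivatives of $J$ and $\Theta$. Then put $m=15c$, and take $N$ large. Norms below are those of $W^{1,4}$ for $\zeta$ and $s$, and of $L^4$ for the values of $J$ and $\Theta$.

By Lemma~\ref{lm:linear}(1) and the contraction principle, any $\zeta$ with $\|\zeta\|,\|J(\zeta)\|\le\Lambda^{-4}$ lies within $2\Lambda\|J(\zeta)\|$ of a zero of $J$. In particular, $J$ has a zero $\zeta_0$ with $\|\zeta_0\|\le\eps$ and $\|\Theta(\zeta_0)\|\le\Lambda^{-13}$.

Suppose that $J(\zeta)=0$, $\|\zeta\|\le\Lambda^{-10}$, and $\theta=\Theta(\zeta)$ satisfies $\|\theta\|\le\Lambda^{-13}$. Lemma~\ref{lm:linear}(2), \eqref{eq:defect}, and Taylor's formula give $s$ with
\[\|s\|\le\Lambda^2\|\theta\|,\qquad\|J(\zeta-s)\|+\|\Theta(\zeta-s)\|\le\Lambda^{-6}\|\theta\|.\]
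Correct $\zeta-s$ to a zero $\zeta'$ of $J$. Then
\[\|\zeta'-\zeta\|\le2\Lambda^2\|\theta\|,\qquad\|\Theta(\zeta')\|\le\|\theta\|/2.\]
Starting from $\zeta_0$, the total displacement is at most $4\Lambda^{-11}$, so the step can be repeated indefinitely. The limit is a holomorphic section of $Z$ tangent to $H$. This proves Proposition~\ref{prop:glue}, and with it Theorem~\ref{th:main}. \qed

\section{Projective equations}\label{sec:proj}

We now derive Theorem~\ref{th:proj} from Theorem~\ref{th:main} by degenerating covers of $X$, an idea of \cite{GHS}. Let $Y$ be projective, let $\kk'=\bigcup_j\kk((s^{1/j}))$ be the field of Puiseux series, and let the derivations of $\F$ act on $\F((s^{1/j}))$ coefficientwise.

We use the following observation twice. Suppose that $w\in\F[[s]]$ is algebraic over $\F(s)$, and let $\F'=\kk'(X)(w)$, the function field of a curve over $\kk'$. It is a differential subfield of $\bigcup_j\F((s^{1/j}))$. By projectivity, a point of $Y(\F')$ belongs to some $Y(\F[[s^{1/j}]])$, so we can set $s=0$ in it, and in the equation \eqref{eq:system} that it satisfies.

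\begin{proof}[Proof of Theorem~\ref{th:proj}]
Assume (1). Let $S\ne\emptyset$ contain the singular points. Choose $e\ge2$ such that for each $x\in S$ there is a solution in the extension of $\F_x$ of degree $e$, and choose $h\in\F$ with a simple zero at each $x\in S$. By Hensel's lemma, the polynomial
\[sw^e+h(w-1)\]
has a root $w\in1+s\F[[s]]$. Over $\kk'(X)$ it is Eisenstein at the points of $S$, so $\F'$ is totally ramified there. The equation thus has solutions in all completions of $\F'$. By Theorem~\ref{th:main} it has a solution in $\F'$, which specializes to a solution in $\F$.

Now assume (2) or (3). By what we have proved, we are free to replace $\F$ by a finite extension. We can then write $\omega=\omega_0+\nu$, where $\nu\in H^0(Y,Q)\otimes\Omega_{\F/\kk}$ and the equation defined by $\omega_0$ has a solution $\sigma\in Y(\F)$. In case (2), take for $\sigma$ a point where $Q$ is generated by global sections, and choose $\nu$ with $\nu(\sigma)=\sigma^*\omega$. In case (3), let $\omega_0$ define the constant equation.

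Let $S$ contain the singular points of $\omega_0$ and the poles of $\nu$, and let $h\in\F$ be a non-constant function that vanishes to high order on $S$. Put $w=h(1+s/h^2)^{1/2}\in\F[[s]]$, so that $w^2=h^2+s$. Over $\F'$, consider the equation defined by
\[\omega_0+(h/w)\nu.\]
It is rationally connected, since $D$ is unchanged. At the points over $S$, the cover is unramified and $w$ is a unit, so there are local solutions by Lemma~\ref{lm:perturb}. The only poles of $h/w$ are simple poles at the ramification points $w=0$, where the pullback of $\nu$ vanishes. So the equation has no other singular points. By Theorem~\ref{th:main}, it has a solution in $\F'$. Setting $s=0$ gives a solution for $\omega_0+\nu=\omega$.
\end{proof}

\section{Examples of rationally connected equations}\label{sec:examples}

\subsection{Flag varieties}

\begin{proof}[Proof of Corollary~\ref{co:opers}]
We may assume that $G$ is not a torus. Grade the nilradical of the opposite Borel subalgebra by height, $\mathfrak n^-=\bigoplus_{j\ge1}\frg_{-j}$. It is generated by $\frg_{-1}$, so $D$ is bracket generating. Let $e\in\frg_{-1}$ be a principal nilpotent. The curve $f(w)=\exp(we)B$ is horizontal, and it is an orbit of a principal $\mathrm{SL}(2)$. The bundle $f^*T$ has an equivariant filtration with quotients $\frg_{-j}\otimes\cO(2j)$, so it is ample. The index of $\cL_f:V_0(T)\to V_0(Q)$ is $\chi(f^*D(-2))=r$. To see that $f$ is very free, it suffices to bound the dimension of the kernel by $r$.

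Write an element of the kernel as the variation $\exp(we)\exp(\lambda\sum s_j)B$ with $s_j(w)\in\frg_{-j}$. Then
\[s_{j+1}'=-[e,s_j]\quad(j\ge1),\qquad s_j(0)=0,\]
and so $s_j=O(w^j)$. The last non-zero component $s_j$ is a global section of $\frg_{-j}\otimes\cO(2j)$ that commutes with $e$. It vanishes to order $j$ at $0$ and, by symmetry, at $\infty$. Hence it is $w^j$ times a constant. The centralizer of $e$ in $\mathfrak n^-$ has dimension $r$, which gives the bound.

The bundle $Q$ is globally generated, so $\Sol(\F)\ne\emptyset$ by Theorem~\ref{th:proj}. At an additional point $x$ where the connection is non-singular, the curve $f$, taken in a flat formal trivialization, is a non-degenerate oper structure. Non-degeneracy is an open condition on $\Sol(\F_x)$, so Theorem~\ref{th:main} gives the result.
\end{proof}

\subsection{Pfaffian systems}

\begin{proof}[Proof of Corollary~\ref{co:tsen}]
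Global sections of $\Omega_{\PP^n}(d_i)$ realize all $1$-jets at a point. Since $n\ge4q$, the jets for which either the $\omega_i$ or the $d\omega_i|_D$ are dependent have codimension at least two. Hence for general $\omega=(\omega_i)$, the complement of $Y$ has codimension at least two, and $Y_{\overline\F}$ is simply connected. A very free horizontal curve persists under deformations of $\omega$, by the surjectivity of $\cL_f$, and it lies in $Y$ by Lemma~\ref{lm:regular}(3). It suffices to find one $\omega$ for which the rational normal curve $f$ is horizontal and very free.

The normal bundle of $f$ is $\mathsf N\simeq\cO(n+2)^{n-1}$. The quadrics containing $f$ are spanned by the $2\times2$ minors of a $2\times n$ matrix. Their differentials give the Koszul surjection $\bigwedge^2\kk^n\otimes\cO\to\mathsf N^\vee(2n)$, whose kernel is $\bigwedge^2(\cO(-1)^{n-1})$. It is therefore surjective on global sections after any positive twist. Also, the sections $\eta$ of $\Omega_{\PP^n}(d_i-2)$ restrict onto $H^0(\Omega_{\PP^1}(nd_i-2n))$.

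Consider tuples $\omega^1$ of forms $\sum a_j\eta_j$, where the $a_j$ are quadrics containing $f$. These forms vanish at the points of $f$, and they contribute to $\cL_f$ the $\cO$-linear term $s\mapsto\sum da_j(s)f^*\eta_j$. By the previous paragraph, every map
\[\phi:\mathsf N\to f^*Q\otimes\Omega_{\PP^1}=\textstyle\bigoplus_i\cO(nd_i-2)\]
arises in this way.

A general $\phi$ is surjective, and its kernel $K$ is \emph{balanced}: the degrees of its summands differ by at most one. Indeed, let $E$ be balanced of rank at least two, and let $L$ be a line bundle whose degree is at least that of each summand of $E$. A general map $E\to L$ is surjective. Its kernel $E'$ satisfies $\Ext^1(E',E)=0$, so $\Hom(E,L)\to\Ext^1(E',E')$ is surjective, and a general kernel is balanced. Apply this to the summands of the target of $\phi$ in increasing order of degree; this order ensures that the maps from the successive kernels extend to $\mathsf N$.

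We have $\operatorname{rk}K=n-1-q\ge2q$ and
\[\chi(K(-2))=n^2-1-\textstyle\sum_i(nd_i-3)\ge2q.\]
Thus $H^1(K(-2))=0$, and $K(-2)$ has $2q$ sections that are independent both at $0$ and at $\infty$. By the first fact, $\phi$ maps $V_0(T)$ onto the sections of $f^*Q\otimes\Omega_{\PP^1}$ that vanish at $0$ and $\infty$.

Finally, let $\omega^0$ be a general tuple for which $f$ is horizontal. The forms $l^{d_i-3}(l\,da-2a\,dl)$, with $l$ linear and $a$ a quadric containing $f$, show that its values at two distinct points of $f$ can be arbitrary conormal vectors. Its components are independent along $f$, since $q<n-1$. On $V_0(T)$, its linearization induces the map
\[\ker\phi\to\operatorname{coker}\phi:s\mapsto\big(\omega^0(s'(0)),\omega^0(s'(\infty))\big),\]
which is surjective by the second fact. Hence $f$ is very free for $\omega=\omega^0+\lambda\omega^1$ with $\lambda$ general.
\end{proof}

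\begin{thebibliography}{99}
\bibitem{AFL} A.~Alarc\'on, F.~Forstneri\v c, and F.~J. L\'opez. Holomorphic Legendrian curves. \emph{Compos. Math.}, 153:1945--1986, 2017.
\bibitem{Ar} D.~Arinkin. Irreducible connections admit generic oper structures. arXiv:1602.08989.
\bibitem{GLC} D.~Arinkin, D.~Beraldo, L.~Chen, J.~F{\ae}rgeman, D.~Gaitsgory, K.~Lin, S.~Raskin, and N.~Rozenblyum. Proof of the geometric Langlands conjecture IV: ambidexterity. arXiv:2409.08670.
\bibitem{BKS} D.~Beraldo, D.~Kazhdan, and T.~M. Schlank. Contractibility of the space of generic opers for classical groups. arXiv:1801.00655.
\bibitem{CT} Y.~Cao and Z.~Tian. Integral Hodge/Tate conjecture of quotient varieties via weak approximation. arXiv:2611.32494.
\bibitem{De} O.~Debarre. \emph{Higher-dimensional algebraic geometry}. Springer, 2001.
\bibitem{DGX} Y.-H. Du, B.~Guo, and S.-Y. Xie. Algebraic approximation and Oka maps for rationally connected fibrations. arXiv:2609.11883.
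\bibitem{FFW} J.~E. Forn{\ae}ss, F.~Forstneri\v c, and E.~F. Wold. Holomorphic approximation: the legacy of Weierstrass, Runge, Oka--Weil, and Mergelyan. In \emph{Advancements in complex analysis}. Springer, 2020.
\bibitem{FZ} E.~Frenkel and X.~Zhu. Any flat bundle on a punctured disc has an oper structure. \emph{Math. Res. Lett.}, 17:27--37, 2010.
\bibitem{Go} A.~Gournay. A Runge approximation theorem for pseudo-holomorphic maps. \emph{Geom. Funct. Anal.}, 22:311--351, 2012.
\bibitem{GHS} T.~Graber, J.~Harris, and J.~Starr. Families of rationally connected varieties. \emph{J. Amer. Math. Soc.}, 16:57--67, 2003.
\bibitem{Gr} M.~Gromov. \emph{Partial differential relations}. Springer, 1986.
\bibitem{HT} B.~Hassett and Yu.~Tschinkel. Weak approximation over function fields. \emph{Invent. Math.}, 163:171--190, 2006.
\bibitem{KMM} J.~Koll\'ar, Y.~Miyaoka, and S.~Mori. Rationally connected varieties. \emph{J. Algebraic Geom.}, 1:429--448, 1992.
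\bibitem{Su} H.~J. Sussmann. Orbits of families of vector fields and integrability of distributions. \emph{Trans. Amer. Math. Soc.}, 180:171--188, 1973.
\bibitem{Ve} J.-L. Verdier. Stratifications de Whitney et th\'eor\`eme de Bertini--Sard. \emph{Invent. Math.}, 36:295--312, 1976.
\bibitem{Wu} P.~Wu. Approximation of sections over real curves. arXiv:2611.41331.
\end{thebibliography}
\end{document}
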